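\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LL}{\mathord{\vdash}}
\newcommand{\RR}{\mathord{\dashv}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\un}[1]{\underline{#1}}
\newcommand{\hr}{\mathsf{r}}
\newcommand{\hv}{\mathsf{v}}
\newcommand{\hk}{\mathsf{k}}
\newcommand{\hi}{\mathsf{i}}
\newcommand{\he}{\mathsf{e}}
\newcommand{\Yes}{\mathsf{Y}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\td}{\mathtt{d}}
\newcommand{\Prog}{\mathcal{P}}
\newcommand{\Rul}{\mathcal{R}}
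\newcommand{\Sep}{\textup{(}$\lozenge$\textup{)}}

\title{Decidable word problems \emph{vs} congruence-free monoids:\\
the Boone--Higman conjecture for semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated semigroup or monoid has a decidable word problem if, and only if, it embeds in a finitely presented congruence-free monoid. This settles the semigroup version of the Boone--Higman conjecture. Our construction echoes the correspondence between quadratic rules and Mealy automata by which Picantin lets a monoid act on its own normal forms. We build a monoid whose relations include the transitions of a Mealy automaton that compares the normal forms of that same monoid. Distinct elements can then be told apart by multiplication alone. It also follows that, over any field, the algebra of a finitely generated monoid with a decidable word problem embeds in a finitely presented simple algebra.
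\end{abstract}

\noindent\textbf{Keywords:} Mealy machine, semigroup, rewriting system, word problem, congruence-free monoid.

\section{Introduction}

A semigroup is \emph{congruence-free} when its only congruences are the equality and the universal relation. For groups, this is simplicity. An argument going back to Kuznetsov shows that a finitely presented congruence-free semigroup has a decidable word problem, and so do its finitely generated subsemigroups. In 1974, Boone and Higman~\cite{BH} obtained a partial converse, both for groups and for semigroups: a decidable word problem yields an embedding in a congruence-free (semi)group, which in turn embeds in a finitely presented one. The conjecture named after them asserts that these two overgroups, or oversemigroups, can be taken equal. Its history for groups is told in~\cite{BBMZ}.

\paragraph*{Two ways to separate elements}
Picantin~\cite{Pic} reads the length-two rules of a quadratic normalisation as the transitions of a Mealy automaton. Under a local condition, the monoid then acts on words over its own generators, and its action on a word made of padding symbols recovers each element. The dual automaton is Thurston's transducer~\cite[Chapter~9]{Ep}, which normalises a word by running over it repeatedly. Elements are thus separated by \emph{finite quotients}. A congruence-free monoid has no proper nontrivial quotient, so its elements have to be separated from within, by \emph{multiplications}. We shall see that a transducer dealing with normal forms serves this second purpose too.

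\paragraph*{The open problem}
The question we address is the following.
\begin{quote}
{\sffamily\bfseries Problem A.} Does every finitely generated semigroup with a decidable word problem embed in a finitely presented congruence-free semigroup?
\end{quote}
Each of the two requirements can be met separately. Congruence-freeness is obtained in~\cite{BH}. Finite presentability is obtained by Murski\u{\i}~\cite{Mur}, and by Birget~\cite{Bir98} with control of the word problem. Meeting both has been approached through examples: the polycyclic monoids~\cite{NP}, Birget's monoid versions of the Thompson--Higman groups~\cite{Bir09}, and the family of Al-Kharousi, Cain, Maltcev, and Umar~\cite{ACMU}, which was introduced as a step towards this conjecture.

For groups, a recent preprint by OpenAI~\cite{OAI} gives a positive answer, even with simple overgroups of type~$F_\infty$. That statement covers the semigroups that embed in a group with a decidable word problem, all of which are cancellative. We use nothing from that preprint and have not compared its method with ours. To our knowledge, Problem~A has remained open.

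\paragraph*{Our contributions}
We answer Problem~A positively, for semigroups and for monoids with identity-preserving embeddings (Theorem~\ref{thm-main}). The monoid we construct has a zero and satisfies a condition stronger than congruence-freeness, which makes its contracted algebra simple over every field (Corollary~\ref{cor-algebra}).

From~\cite{Pic} we take the idea of a transducer working on normal forms. As in that paper, transitions correspond to quadratic relations, and the generators of a monoid can serve both as a machine and as the data of this machine. Several other ingredients are classical. Machines have been simulated by relations since Post~\cite{Post}, and machines that halt from every configuration appear in Davis~\cite{Davis}. Kleene's recursion theorem is used to make a local system simulate itself in the tilings of Durand, Romashchenko, and Shen~\cite{DRS}. Relations closed under a substitution are made finite by a stable letter in~\cite{Gri,Bar}. Our task is to show that a monoid can test its own equalities without collapsing.

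\paragraph*{Organisation}
Section~\ref{sec-example} explains the difficulties on a small example. Section~\ref{sec-mealy} turns a program into iterated runs of a Mealy automaton, and Section~\ref{sec-rewriting} collects what we need about rewriting and congruence-freeness. Section~\ref{sec-main} contains the construction and the main results. Section~\ref{sec-ex} gives examples and a further problem.

\section{A preliminary example}\label{sec-example}

This section is informal and is not used in the proofs. The polycyclic monoid is
\[
\langle\, x,y,x',y' : x'x=y'y=1,\ x'y=y'x=0\,\rangle .
\]
It contains the free monoid on $x$ and $y$, and the primed letters compare words. For instance, left multiplication by $y'x'$ sends $xy$ to~$1$ and $yx$ to~$0$. A congruence that identifies $xy$ with $yx$ therefore identifies $1$ with~$0$, and is universal.

Suppose now that we want to embed the free commutative monoid instead. Adding the relation $xy=yx$ makes everything collapse, for the reason just given. The comparison looks at words, whereas it should look at elements. So we should normalise before comparing. Here the transducer of the rule $yx\to xy$ performs one pass of a bubble sort, and its transitions can be added as relations.

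Two difficulties appear. First, the relations also apply to incomplete or meaningless configurations of the transducer, and these must not cause a collapse. Second, the states of the transducer are new generators, so there are new elements to compare. A second transducer could do that, then a third, but the presentation would become infinite. We shall instead spell all generators in a fixed five-letter alphabet, and use a single transducer that knows all the rules, including its own.

\section{Mealy automata and iterated runs}\label{sec-mealy}

\begin{definition}
A \emph{Mealy automaton} consists of a finite stateset~$Q$, a finite alphabet~$\Lambda$, and a map $Q\times\Lambda\to\Lambda\times Q$. We write its transitions as quadratic rules $q\,\lambda\to\lambda'\,q'$. A \emph{run} from~$q$ on a word~$w$ applies these rules to $qw$ until it reaches a word $w'q'$. It then \emph{outputs}~$w'$ and \emph{ends} in~$q'$.
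\end{definition}

We fix the alphabets
\[
\Gamma=\{\ta,\tb,\tc,\td,\#\}\qquad\text{and}\qquad\Gamma_\square=\Gamma\sqcup\{\square\}.
\]
A \emph{program} is a Turing machine that reads a $\Gamma$-word and either answers yes, answers no, or does not halt. From a program~$\Prog$ one can compute a finite set $\Lambda\supseteq\Gamma_\square\sqcup\{\star,\Yes,\No\}$ and a map $f\colon\Lambda^3\to\Lambda$ with the following properties.
\begin{itemize}
\item[(F1)] We have $f(\lambda,\mu,\nu)=\star$ if, and only if, $\mu=\star$.
\item[(F2)] Let $u\in\Gamma^*$ and let $\xi$ be an infinite word over~$\Gamma_\square$. Put $z^0_1z^0_2\cdots=u\,\square\,\xi$, and
\[
z^k_0=\star,\qquad z^{k+1}_j=f(z^k_{j-1},z^k_j,z^k_{j+1})\qquad(k\ge0,\ j\ge1).
\]
If $\Prog$ answers yes on~$u$, then $z^k_1$ is never~$\No$, and is~$\Yes$ for all large~$k$. If it answers no, the same holds with $\Yes$ and~$\No$ exchanged.
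\end{itemize}
This is the usual coding of a one-tape machine as a cellular automaton. The head is created in the cell next to~$\star$, which stays marked afterwards. The machine turns the first~$\square$ into an end marker and pushes it to the right whenever it needs room, overwriting~$\xi$. It finally writes its answer in the first cell and stops.

\begin{definition}
The \emph{register} of~$\Prog$ is the Mealy automaton with stateset~$\Lambda^2$, alphabet~$\Lambda$, and transitions
\[
[\lambda,\mu]\ \nu\ \longrightarrow\ f(\lambda,\mu,\nu)\ [\mu,\nu].
\]
Run it on a word~$w$, then on the output, and so on, always from the state $[\star,\star]$. The first time a run ends in a state of the form $[\star,\mu]$, we call $\mu$ the \emph{verdict} of~$w$.
\end{definition}

\begin{lemma}\label{lem-verdict}
Every $\Lambda$-word has a verdict. Moreover, let $w$ be a $\Gamma_\square$-word and let $u$ be its longest prefix in~$\Gamma^*$. If $\Prog$ answers yes on~$u$, the verdict of $w\,\square^m$ is never~$\No$, and is~$\Yes$ for all large~$m$. The symmetric statement holds if $\Prog$ answers no.
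\end{lemma}

\begin{proof}
The empty word has verdict~$\star$. For $n\ge1$, the run on $\lambda_1\cdots\lambda_n$ ends in $[\lambda_{n-1},\lambda_n]$, and its $j$th output letter is $f(\lambda_{j-2},\lambda_{j-1},\lambda_j)$, where $\lambda_{-1}=\lambda_0=\star$. By~(F1), the output of the $k$th run begins with $\star^k$ for $k\le n$. So a verdict is reached in at most $n$ runs.

Now write $w\,\square^\omega=u\,\square\,\xi$, and let $n\ge1$ be the length of $w\,\square^m$. By induction on $k<n$, the output of the $k$th run on this word is $\star^kz^k_1\cdots z^k_{n-k}$. By~(F1), no $z^k_j$ with $j\ge1$ equals~$\star$. The verdict is thus given by the $n$th run and equals~$z^{n-1}_1$. We conclude by~(F2).
\end{proof}

\section{Rewriting systems and congruence-free monoids}\label{sec-rewriting}

We work in the free monoid with zero $\Sigma^*\cup\{0\}$, and write~$1$ for the empty word. A \emph{rule} is a pair $\ell\to r$ with $\ell\in\Sigma^+$ and $r\in\Sigma^*\cup\{0\}$. It gives the \emph{steps} $x\ell y\to xry$ for $x,y\in\Sigma^*$, and the displayed occurrence of~$\ell$ is a \emph{redex}. The element~$0$ is irreducible.

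A set of rules is \emph{convergent} if it is terminating and confluent. In that case, each element of the monoid with zero that it presents has exactly one irreducible representative. By Newman's lemma, a terminating system is confluent as soon as any two steps with overlapping redexes can be joined, and it suffices to join them on the factor covered by the two redexes~\cite{BO}. A finite presentation as a monoid with zero gives finite presentations as a monoid and as a semigroup, by adding letters for $0$ and~$1$.

\begin{definition}
A monoid~$B$ with a zero $0\ne1$ satisfies \emph{Condition}~\Sep\ if, for every nonzero $s\in B$ and every finite set $F\subseteq B\setminus\{s\}$, there exist $x,y\in B$ with
\[
xsy=1\qquad\text{and}\qquad xFy\subseteq\{0\}.
\]
\end{definition}

Such a monoid is congruence-free: a congruence that identifies two distinct elements identifies $1$ with~$0$, hence every element with~$0$.

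The next lemma will only be used to make embeddings preserve the identity.

\begin{lemma}\label{lem-corner}
Let $B$ be a finitely presented monoid satisfying Condition~\Sep, and let $e\in B$ be a nonzero idempotent. Then the monoid $eBe$ is finitely presented and satisfies Condition~\Sep.
\end{lemma}

\begin{proof}
For Condition~\Sep, replace $x$ and~$y$ with $exe$ and~$eye$.

Choose $x,y$ with $xey=1$. The map $\psi(b)=eybxe$ is a semigroup morphism from $B$ to~$eBe$. The elements $\alpha=exe$ and $\beta=eye$ satisfy
\[
\alpha\,\psi(b)\,\beta=ebe\qquad\text{and}\qquad\beta\alpha=\psi(e).
\]
Take a finite semigroup presentation $\langle X:R\rangle$ of~$B$, and an $X$-word $w_b$ for each $b\in B$. Let $\widetilde X$ be a copy of~$X$, evaluated in $eBe$ through~$\psi$. Then $Y=\widetilde X\sqcup\{\alpha,\beta\}$ generates~$eBe$. The copy $\widetilde R$ of~$R$ holds in $eBe$, and so do the relations
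\[
\beta\alpha=\widetilde{w_e},\qquad 1=\alpha\,\widetilde{w_e}\,\beta,\qquad g=\alpha\,\widetilde{w_g}\,\beta\quad(g\in Y).
\]
The displayed relations turn any $Y$-word of value~$b$ into a word $\alpha\widetilde w\beta$ where $w$ represents~$b$. Then $\widetilde R$ turns it into $\alpha\widetilde{w_b}\beta$. These finitely many relations therefore present~$eBe$.
\end{proof}

We use two published results. The first is a consequence of the main theorem of~\cite{Bir98}, which even preserves the time complexity. The second is Kleene's recursion theorem.

\begin{theorem}[\cite{Bir98}]\label{thm-birget}
Every finitely generated semigroup with a decidable word problem embeds in a finitely presented semigroup with a decidable word problem.
\end{theorem}

\begin{theorem}[{\cite[Chapter~11]{Rogers}}]\label{thm-kleene}
For every total computable map $\Prog\mapsto\Prog'$ from programs to programs, there is a program~$\Prog$ that computes the same partial function as~$\Prog'$.
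\end{theorem}

\section{From a decidable word problem to a congruence-free monoid}\label{sec-main}

Throughout this section, $M$ is a finitely presented monoid with a decidable word problem, and $A$ is an ordered finite generating set of~$M$. We first attach a rewriting system to an arbitrary program~$\Prog$, with $\Lambda$ and~$f$ as in Section~\ref{sec-mealy}. The program will be chosen afterwards.

\begin{definition}\label{def-alphabet}
A \emph{cell} is a pair $c=(\gamma,\lambda)\in\Gamma_\square\times\Lambda$, with \emph{input symbol}~$\gamma$ and \emph{work symbol}~$\lambda$. The finite alphabet~$\Sigma$ is the disjoint union of $A$, of~$\Gamma$, and of
\begin{itemize}
\item two \emph{brackets} $\LL$ and~$\RR$;
\item a \emph{left cell}~$\ov c$ and a \emph{right cell}~$\un c$ for each cell~$c$;
\item the \emph{heads} $\hr,\hv,\hk,\hi,\he$ and $[\lambda,\mu]$ for $\lambda,\mu\in\Lambda$.
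\end{itemize}
For $\gamma\in\Gamma_\square$, we abbreviate $\ov{(\gamma,\gamma)}$ to~$\ov\gamma$ and $\un{(\gamma,\gamma)}$ to~$\un\gamma$. These notations extend letterwise to words, with $\ov0=\un0=0$.

The \emph{weight} $\|x\|$ of a letter~$x$ is~$1$ if $x$ is in~$A$, is a head, is~$\td$, or is a left or right cell with input symbol~$\td$. It is~$0$ otherwise. Weights add up along words, and $\|0\|=0$.

Enumerate $\Sigma=\{x_1,x_2,\ldots\}$. The \emph{quotation} is the morphism~$\varphi$ given by
\[
\varphi(x_j)=\ta\,\tb^{\,j}\,\td^{\,2\|x_j\|}\,\tc,\qquad\varphi(0)=0.
\]
\end{definition}

We call the words $\varphi(x_j)$ \emph{codewords}. They are pairwise distinct and do not contain~$\#$. Two occurrences of codewords in a word are equal or disjoint. Hence, for $\ell\in\Sigma^+$, the occurrences of $\varphi(\ell)$ in $\varphi(w)$ correspond exactly to those of $\ell$ in~$w$. Note also that
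\begin{equation}\label{eq-double}
\|\varphi(w)\|=2\,\|w\|.
\end{equation}

\begin{definition}\label{def-rules}
The system $\Rul(\Prog)$ is the smallest set of rules with the following properties. It contains the rules
\begin{equation}\tag{M}
w\to w'
\end{equation}
where $w\in A^+$ and $w'\ne w$ is the shortlex least $A$-word equal to~$w$ in~$M$. It contains the quadratic rules
\begin{align}
\hr\,\gamma&\to\ov\gamma\,\hr&&\text{for }\gamma\in\Gamma,\tag{T1}\\
\hr\,\RR&\to\hv\,\RR,\tag{T2}\\
\ov\gamma\,\hv&\to\hv\,\un\gamma&&\text{for }\gamma\in\Gamma,\tag{T3}\\
\LL\,h&\to\LL\,[\star,\star]&&\text{for }h\in\{\hv,\hk,\hi\},\tag{T4}\\
[\lambda,\mu]\,\un{(\gamma,\nu)}&\to\ov{(\gamma,f(\lambda,\mu,\nu))}\,[\mu,\nu]&&\text{for every cell }(\gamma,\nu),\tag{T5}\\
[\lambda,\mu]\,\RR&\to
\begin{cases}
\hk\,\RR&\text{if }\lambda\ne\star,\\
\he&\text{if }[\lambda,\mu]=[\star,\Yes],\\
0&\text{if }[\lambda,\mu]=[\star,\No],\\
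\hi\,\un\square\,\RR&\text{otherwise,}
\end{cases}\tag{T6}\\
\ov c\,\hk&\to\hk\,\un c&&\text{for every cell }c,\tag{T7}\\
\ov{(\gamma,\nu)}\,\hi&\to\hi\,\un\gamma&&\text{for every cell }(\gamma,\nu),\tag{T8}\\
\ov c\,\he&\to\he&&\text{for every cell }c,\tag{T9}\\
\LL\,\he&\to1.\tag{T10}
\end{align}
With every rule $\ell\to r$, it contains the quoted rule
\begin{equation}\tag{Q}
\varphi(\ell)\to\varphi(r).
\end{equation}
With every step $u\to u'$ such that $u\in\Gamma^*$, it contains the copied rules
\begin{equation}\tag{C}
\ov u\,\hr\to\ov{u'}\,\hr\qquad\text{and}\qquad\hv\,\un u\,\RR\to\hv\,\un{u'}\,\RR.
\end{equation}
\end{definition}

The head $\hr$ reads a $\Gamma$-word into cells, and $\hv$ verifies that these cells extend to a left bracket. Rules~(T5) are the transitions of the register, and $\hk$ comes back for the next run. After an inconclusive verdict, $\hi$ initialises the work symbols again on a longer tape. After a positive verdict, $\he$ erases everything.

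Three observations follow from the definition.
\begin{itemize}
\item Only rules~(Q) apply to a $\Gamma$-word, and they produce a $\Gamma$-word or~$0$.
\item Every rule $\ell\to r$ satisfies $\|\ell\|\ge1$ and $\|r\|\le\|\ell\|$. This is clear for (M) and~(T), and is inherited by (Q) and~(C).
\item The rules with a given left-hand side~$\ell$ form a finite list, computable from $\Prog$ and~$\ell$. Indeed, $M$ has a decidable word problem, while (Q) and~(C) refer only to rules with shorter left-hand sides. Computing this list does not involve running~$\Prog$.
\end{itemize}

\begin{definition}\label{def-fixed}
For a program~$\Prog$, let $\Prog'$ be the following program. On input $u\in\Gamma^*$, it applies steps of $\Rul(\Prog)$, following some fixed strategy, until none is possible. It answers yes if the result has the form $z\#z$ with $z\in\{\ta,\tb,\tc,\td\}^*$. It answers no otherwise, in particular if the result is~$0$.

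By Theorem~\ref{thm-kleene}, we can fix from now on a program~$\Prog$ that computes the same partial function as~$\Prog'$. We put $\Rul=\Rul(\Prog)$.
\end{definition}

We do not know yet that $\Prog$ always halts. This will be proved together with the termination of~$\Rul$. We begin with the behaviour of the quadratic rules alone.

\begin{lemma}\label{lem-tape}
Let $w=\LL\,[\star,\star]\,\un{c_1}\cdots\un{c_n}\,\RR$, where the $c_j$ are arbitrary cells. Let $u$ be the longest prefix in~$\Gamma^*$ of the word of their input symbols, and assume that $\Prog$ halts on~$u$. Then there is a unique maximal derivation from~$w$ by rules~\textup{(T)}, and it ends with $1$ or~$0$. If $\un{c_1}\cdots\un{c_n}=\un u$, it ends with~$1$ exactly when $\Prog$ answers yes on~$u$.
\end{lemma}

\begin{proof}
There is a single head, so at most one rule~(T) applies at any time. Rules (T4)--(T7) perform the iterated runs of the register on the work symbols and preserve the input symbols. By Lemma~\ref{lem-verdict}, a verdict is reached. The verdict~$\Yes$ leads to~$1$ by (T9) and~(T10), and the verdict~$\No$ leads to~$0$.

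After any other verdict, (T6) appends an input symbol~$\square$, (T8) resets each work symbol to the input symbol of its cell, and the runs start again. From then on, the second part of Lemma~\ref{lem-verdict} applies. So a verdict $\Yes$ or~$\No$ is eventually reached, and it agrees with the answer of $\Prog$ on~$u$. If $\un{c_1}\cdots\un{c_n}=\un u$, this applies from the very first run.
\end{proof}

The \emph{block} of an occurrence of a head~$h$ in a word is the longest factor around it of the form
\[
\LL^{\varepsilon}\ (\text{left cells})\ \,h\,\ (\text{right cells and letters of }\Gamma)\ \RR^{\varepsilon'},\qquad\varepsilon,\varepsilon'\in\{0,1\}.
\]
The letters allowed on the two sides of~$h$ form disjoint sets without heads, so distinct heads have disjoint blocks. Each redex of a rule (T) or~(C) contains exactly one head and lies in its block.

\begin{proposition}\label{prop-term}
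The system $\Rul$ is terminating, and $\Prog$ halts on every input.
\end{proposition}

\begin{proof}
We show by induction on~$n$ that no infinite derivation starts from a word of weight at most~$n$. No rule applies to a word of weight~$0$, so let $n\ge1$. Note that an infinite derivation never reaches~$0$.

\smallskip
Consider first an infinite derivation from a $\Gamma$-word of weight at most~$n$. Call a letter \emph{loose} if it lies in no occurrence of a codeword. A step replaces a product of codewords with a possibly empty product of codewords, and leaves the other occurrences of codewords intact. So it creates no loose letter, and the loose letters are eventually always the same. They then cut the word into factors $\varphi(w_j)$, and every further step is the quotation of a step on one of the~$w_j$. By~\eqref{eq-double}, we have $\|w_j\|\le n/2<n$, which contradicts the induction hypothesis.

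Thus $\Rul$ terminates on $\Gamma$-words of weight at most~$n$. By Definition~\ref{def-fixed}, $\Prog$ halts on these words.

\smallskip
Consider now an infinite derivation from an arbitrary word of weight at most~$n$. We exclude the various rules in four stages, discarding an initial part of the derivation when needed.

(1) Steps~(M) decrease the subword of $A$-letters in the shortlex order, and the other steps leave it unchanged. No step increases the number of heads, (T10) decreases it, and a head~$\he$ never turns into another head. We may therefore assume that there is no step (M) or~(T10), and that no head becomes~$\he$.

(2) Left cells are created only by (T1), (T5), and the first rule~(C). In each case, the first head to their right is not~$\he$. So the number of left cells between a given head~$\he$ and the previous head, or the start of the word, never increases. Each step~(T9) at this head decreases it. We may therefore assume that there is no step~(T9).

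(3) Let $\pi\colon\Sigma^*\to\Gamma^*$ be the morphism that fixes~$\Gamma$, maps a left or right cell to its input symbol if the latter is in~$\Gamma$, and erases all other letters. It does not increase weights. A step $w\to w'$ by (Q) or~(C) induces a step $\pi(w)\to\pi(w')$. The remaining steps~(T) leave $\pi(w)$ unchanged. By the case of $\Gamma$-words, we may assume that there is no step (Q) or~(C).

(4) Each remaining step rewrites a block into a word of the same form, with the same brackets. So the blocks evolve independently, and one of them is rewritten infinitely often. Its head crosses finitely many letters in one direction between two turns, and it turns only at brackets. Hence some step~(T4) is followed by a complete crossing up to~$\RR$. Just after this step, the block has the form considered in Lemma~\ref{lem-tape}. The word~$u$ of that lemma has weight at most~$n$, so $\Prog$ halts on it. The block is then rewritten only finitely often, a contradiction.
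\end{proof}

\begin{proposition}\label{prop-conf}
The system $\Rul$ is convergent.
\end{proposition}

\begin{proof}
The words of weight at most~$n$, together with~$0$, are closed under steps. We prove confluence on this set by induction on~$n$, using Proposition~\ref{prop-term} and Newman's lemma. The case $n=0$ is trivial, so let $n\ge1$.

Two overlapping redexes of rules~(Q) cover a factor $\varphi(w)$ with $\|w\|\le n/2$, and the two steps are quotations of steps from~$w$. The latter can be joined by the induction hypothesis, and quoting the joining derivations joins the former. Hence
\begin{equation}\label{eq-gamma}
\text{$\Rul$ is confluent on $\Gamma$-words of weight at most $n$.}
\end{equation}

A redex of~(M) can only overlap another redex of~(M), and both results then reduce to the same shortlex least word. A redex of~(Q) can only overlap a redex of (Q) or~(T1). Any other two overlapping redexes lie in the same block, hence share their head. At a head other than $\hr$ and~$\hv$, at most one rule applies.

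Two rules~(C) at the same head correspond to two steps from a single $\Gamma$-word (for the head~$\hr$, the longer of the two words involved). These steps can be joined by~\eqref{eq-gamma}, and the joining steps yield rules~(C).

Five cases remain. In each, $u\to u'$ is a step on a $\Gamma$-word and $\gamma\in\Gamma$. In the first four, both results reduce to the word indicated below, by rules (T1)--(T3) and at most one rule~(C). This includes the case $u'=0$.
\[
\begin{array}{l|l|l}
\text{rules}&\text{factor}&\text{common descendant}\\ \hline
\text{(T1) and (Q)}&\hr\,u&\ov{u'}\,\hr\rule{0pt}{13pt}\\[2pt]
\text{(C) and (T1)}&\ov u\,\hr\,\gamma&\ov{u'\gamma}\,\hr\\[2pt]
\text{(C) and (T2)}&\ov u\,\hr\,\RR&\hv\,\un{u'}\,\RR\\[2pt]
\text{(T3) and (C)}&\ov\gamma\,\hv\,\un u\,\RR&\hv\,\un{\gamma u'}\,\RR
\end{array}
\]

The last case is that of (T4) and~(C) on the factor $\LL\,\hv\,\un u\,\RR$. By Lemma~\ref{lem-tape}, the result of~(T4) reduces to $1$ or~$0$ according to the answer of $\Prog$ on~$u$. If $u'\ne0$, the result of~(C) likewise reduces to $1$ or~$0$ according to the answer on~$u'$. By~\eqref{eq-gamma}, $u$ and~$u'$ have the same unique irreducible descendant, so the two answers agree by Definition~\ref{def-fixed}. If $u'=0$, the irreducible descendant of~$u$ is~$0$ and the answer on~$u$ is no, so both results reduce to~$0$.
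\end{proof}

Let $H$ be the monoid with zero presented by~$\Rul$. For $g\in H$, put
\[
p=\LL\,\hr\qquad\text{and}\qquad q_g=\#\,\varphi(g)\,\RR.
\]
The next lemma shows that $q_g$ is well defined and that $H$ tests its own equalities.

\begin{lemma}\label{lem-test}
The monoid $M$ embeds in~$H$, and its image avoids~$0$. The quotation induces an injective endomorphism of~$H$. For $g,h\in H$ with $g\ne0$, we have
\begin{equation}\label{eq-test}
p\,\varphi(h)\,q_g=\begin{cases}1&\text{if }h=g,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Rules~(M) give a morphism from $M$ to~$H$. The shortlex least representatives of the elements of~$M$ are irreducible, so their images are distinct and nonzero. Rules~(Q) show that $\varphi$ induces an endomorphism. It is injective because $\varphi$ maps distinct irreducible words to distinct irreducible words.

Equation~\eqref{eq-test} is clear for $h=0$. Otherwise, let $w$ and~$w'$ be the irreducible words representing $h$ and~$g$. The word $u=\varphi(w)\,\#\,\varphi(w')$ is irreducible, so $\Prog$ answers yes on~$u$ exactly when $w=w'$. Rules (T1)--(T4) lead from $\LL\,\hr\,u\,\RR$ to $\LL\,[\star,\star]\,\un u\,\RR$, and Lemma~\ref{lem-tape} applies.
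\end{proof}

The presentation of~$H$ is infinite, and \eqref{eq-test} separates only quoted elements. Making the quotation a conjugation solves both problems.

\begin{definition}
Let $\widehat H\supseteq H$ be the direct limit of $H\xrightarrow{\varphi}H\xrightarrow{\varphi}\cdots$. Thus $\varphi$ extends to an automorphism of~$\widehat H$, and every element of~$\widehat H$ is mapped into~$H$ by all large powers of~$\varphi$. The monoid~$B$ consists of~$0$ and of the symbols $h\,t^k$ with $h\in\widehat H\setminus\{0\}$ and $k\in\mathbb Z$. Its product is
\[
(h\,t^k)(h'\,t^{k'})=h\,\varphi^k(h')\,t^{k+k'},
\]
where $0\,t^k$ means~$0$. We call $k$ the \emph{degree} of the nonzero element~$h\,t^k$.
\end{definition}

In other words, $B$ is the semidirect product $\widehat H\rtimes\mathbb Z$ with the ideal $\{0\}\times\mathbb Z$ collapsed to a point. It contains~$\widehat H$, hence~$M$.

\begin{proposition}\label{prop-fp}
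The monoid $B$ is finitely presented.
\end{proposition}

\begin{proof}
Let $B'$ be the monoid with zero generated by $\Sigma\sqcup\{t,t^{-1}\}$, subject to a finite set of defining relations of~$M$, to the relations (T1)--(T10), and to
\[
tt^{-1}=t^{-1}t=1,\qquad t\,x\,t^{-1}=\varphi(x)\quad(x\in\Sigma).
\]
This presentation is finite, and $B'$ maps onto~$B$.

Every rule of~$\Rul$ holds in~$B'$, by induction on its construction. This is clear for (M) and~(T). A rule~(Q) follows from the rule it quotes by conjugation. Rules~(C) follow from $u=u'$, because (T1)--(T3) give
\[
\ov u\,\hr=\hr\,u\qquad\text{and}\qquad\hv\,\un u\,\RR=\hr\,u\,\RR.
\]
So equalities of~$H$ hold in~$B'$.

Using $tx=\varphi(x)t$ and $xt^{-1}=t^{-1}\varphi(x)$, we can write any two elements of~$B'$ as $t^{-i}w\,t^{j}$ and $t^{-i}w'\,t^{j'}$, with $w,w'\in\Sigma^*\cup\{0\}$ and the same~$i$. Suppose that they have the same image in~$B$. Then either $w=w'=0$ in~$H$, or $j=j'$ and $w=w'$ in~$H$. In both cases they are equal in~$B'$.
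\end{proof}

\begin{proposition}\label{prop-sep}
The monoid $B$ satisfies Condition~\Sep.
\end{proposition}

\begin{proof}
Let $s\ne0$, and let $F$ be a finite subset of $B\setminus\{s\}$. We apply successive maps of the form $z\mapsto xzy$ to $s$ and to~$F$. After a right multiplication by a power of~$t$ and a conjugation by a large power of~$t$, we have $s=\varphi(g)$ with $g\in H$, and each element of~$F$ has the form $\varphi(h)t^k$ with $h\in H$. By~\eqref{eq-test}, the map $z\mapsto p\,z\,q_g$ then sends $s$ to~$1$ and the elements of~$F$ of degree~$0$ to~$0$. The other elements vanish or keep their nonzero degree.

It now suffices to find, for each $z\ne0$ of nonzero degree, elements $x,y\in\widehat H$ with
\[
xy=1\qquad\text{and}\qquad xzy=0.
\]
Indeed, multiplication by $x$ and~$y$ fixes $1$ and~$0$ and preserves the degree of any element it does not kill, so the remaining elements of~$F$ can be killed one at a time.

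Let $z$ have degree $k$ or~$-k$ with $k\ge1$. We may replace $z$ with a conjugate by a power of~$t$, so assume that $z=\varphi^{k+1}(h)\,t^k$ or $z=t^{-k}\varphi^{k+1}(h)$ with $h\in H$. Put $q=q_1=\#\,\RR$, so that $pq=1$ by~\eqref{eq-test}. For $m\in\{1,2\}$, the elements
\[
x=p\,\varphi^k(p^m)\qquad\text{and}\qquad y=\varphi^k(q^m)\,q
\]
satisfy $xy=1$. In the two cases respectively, we get
\begin{align*}
xzy&=p\ \varphi^k\Bigl(p^m\,\varphi\bigl(h\,\varphi^{k-1}(q)^m\bigr)\,q\Bigr)\ t^k,\\
xzy&=t^{-k}\ \varphi^k\Bigl(p\,\varphi\bigl(\varphi^{k-1}(p)^m\,h\bigr)\,q^m\Bigr)\ q.
\end{align*}
By~\eqref{eq-test}, the first product is~$0$ unless $h\,\varphi^{k-1}(q)^m=1$. If this equality held for both $m=1$ and $m=2$, we would have $\varphi^{k-1}(q)=1$, hence $q=1$. Likewise, the second product is~$0$ for some~$m$ unless $p=1$. But $\#\,\RR$ and $\LL\,\hr$ are nonempty irreducible words, so $q\ne1$ and $p\ne1$.
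\end{proof}

Lemma~\ref{lem-test} and Propositions~\ref{prop-fp} and~\ref{prop-sep} now combine to answer Problem~A.

\begin{theorem}\label{thm-main}
A finitely generated semigroup~$S$ has a decidable word problem if, and only if, it embeds in a finitely presented congruence-free monoid. The latter can be chosen to satisfy Condition~\Sep, with the image of~$S$ avoiding~$0$. If $S$ is a monoid, the embedding can moreover be chosen to preserve the identity.
\end{theorem}

\begin{proof}
Assume that $S$ has a decidable word problem. By Theorem~\ref{thm-birget} and after adjoining an identity, $S$ embeds as a semigroup in a finitely presented monoid~$M$ with a decidable word problem. The associated monoid~$B$ is finitely presented, satisfies Condition~\Sep, and contains $M$ in $B\setminus\{0\}$. If $S$ has an identity, its image~$e$ is a nonzero idempotent, and Lemma~\ref{lem-corner} allows us to replace $B$ with~$eBe$.

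The converse is the classical argument. Given two words $w,w'$ over the generators of a nontrivial finitely presented congruence-free monoid, search for a derivation of $w=w'$ from the relations. In parallel, search for derivations of $x=1$ for all generators~$x$ from the relations together with $w=w'$. Exactly one search succeeds. Decidability then passes to finitely generated subsemigroups.
\end{proof}

\begin{corollary}\label{cor-algebra}
Let $S$ be a finitely generated monoid with a decidable word problem. For every field~$K$, the monoid algebra $K[S]$ is a unital subalgebra of a finitely presented simple $K$-algebra.
\end{corollary}

\begin{proof}
Let $B$ be the monoid given by Theorem~\ref{thm-main}. Consider its contracted algebra, which has basis $B\setminus\{0\}$ and in which the zero of~$B$ is the zero vector. It contains $K[S]$, and a finite presentation of~$B$ as a monoid with zero presents it as an algebra. Let $\sum_i\kappa_is_i$ be one of its elements, with the $s_i$ distinct and nonzero and $\kappa_1\ne0$. Condition~\Sep\ gives $x,y$ with $x\bigl(\sum_i\kappa_is_i\bigr)y=\kappa_1\cdot1$. So every nonzero ideal contains~$1$.
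\end{proof}

\section{Examples and counterexamples}\label{sec-ex}

We start with the two classes compared in~\cite{Pic}.

\begin{example}
Automatic monoids and automaton monoids have decidable word problems, so Theorem~\ref{thm-main} applies to all of them. This includes the plactic and Chinese monoids of rank at least~$2$, which are not cancellative, and Malcev's cancellative monoid that embeds in no group. No embedding theorem for groups applies to these monoids.

The monoid~$B$ of Section~\ref{sec-main} is never an automaton monoid, although a Mealy automaton is part of its presentation. Indeed, it is infinite and congruence-free, hence not residually finite.
\end{example}

The heads $\hv$ and~$\hi$ do almost the same work. The next example shows why they are kept apart.

\begin{example}
Suppose that (T3) were also allowed for $\gamma=\square$. Let $u=\varphi([\star,\No]\,\RR)$, which equals~$0$, and consider the word
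\[
\LL\ \ov\#\ \ov\square\ \hr\,u\,\RR.
\]
It equals~$0$, since it contains~$u$. On the other hand, the modified rules would start the register on the input symbols $\#\,\square\,u$. The program reads only the prefix~$\#$ and answers yes, so the word would equal~$1$. The monoid would collapse because of a configuration that no intended computation ever reaches. With Definition~\ref{def-rules}, the head~$\hv$ simply stops at~$\ov\square$.
\end{example}

Finally, $B$ is finitely presented, but the convergent system that solves the word problem of~$H$ is infinite because of rules (M), (Q), and~(C). Our proof therefore does not decide the following strengthening of Problem~A.
\begin{quote}
{\sffamily\bfseries Problem B.} Does every finitely generated semigroup with a decidable word problem embed in a congruence-free monoid presented by a finite convergent rewriting system?
\end{quote}

\begin{thebibliography}{99}

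\bibitem{ACMU} F.~Al-Kharousi, A.~J. Cain, V.~Maltcev, and A.~Umar. A countable family of finitely presented infinite congruence-free monoids. \emph{Acta Sci. Math. (Szeged)}, 81, 2015.

\bibitem{Bar} L.~Bartholdi. Endomorphic presentations of branch groups. \emph{J. Algebra}, 268:419--443, 2003.

\bibitem{BBMZ} J.~Belk, C.~Bleak, F.~Matucci, and M.~C.~B. Zaremsky. Progress around the Boone--Higman conjecture. arXiv:2306.16356.

\bibitem{Bir98} J.-C. Birget. Time-complexity of the word problem for semigroups and the Higman embedding theorem. \emph{Internat. J. Algebra Comput.}, 8:235--294, 1998.

\bibitem{Bir09} J.-C. Birget. Monoid generalizations of the Richard Thompson groups. \emph{J. Pure Appl. Algebra}, 213:264--278, 2009.

\bibitem{BO} R.~V. Book and F.~Otto. \emph{String-Rewriting Systems}. Springer, 1993.

\bibitem{BH} W.~W. Boone and G.~Higman. An algebraic characterization of groups with soluble word problem. \emph{J. Austral. Math. Soc.}, 18:41--53, 1974.

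\bibitem{Davis} M.~Davis. A note on universal Turing machines. In \emph{Automata Studies}. Princeton University Press, 1956.

\bibitem{DRS} B.~Durand, A.~Romashchenko, and A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.}, 78:731--764, 2012.

\bibitem{Ep} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson, and W.~P. Thurston. \emph{Word Processing in Groups}. Jones and Bartlett, 1992.

\bibitem{Gri} R.~I. Grigorchuk. An example of a finitely presented amenable group not belonging to the class $EG$. \emph{Sb. Math.}, 189:75--95, 1998.

\bibitem{Mur} V.~L. Murski\u{\i}. Isomorphic embeddability of a semigroup with an enumerable set of defining relations into a finitely presented semigroup. \emph{Mat. Zametki}, 1:217--224, 1967.

\bibitem{NP} M.~Nivat and J.-F. Perrot. Une g\'en\'eralisation du mono\"{\i}de bicyclique. \emph{C. R. Acad. Sci. Paris S\'er.~A}, 271:824--827, 1970.

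\bibitem{OAI} OpenAI. Simple $F_\infty$ overgroups of groups with decidable word problem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Pic} M.~Picantin. Automatic semigroups \emph{vs} automaton semigroups. arXiv:1609.09364.

\bibitem{Post} E.~L. Post. Recursive unsolvability of a problem of Thue. \emph{J. Symbolic Logic}, 12:1--11, 1947.

\bibitem{Rogers} H.~Rogers, Jr. \emph{Theory of Recursive Functions and Effective Computability}. McGraw-Hill, 1967.

\end{thebibliography}

\end{document}
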